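\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Pointwise comparison results for the fractional Laplacian\\ and a conjecture of P\'olya and Szeg\H{o}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Talenti's pointwise inequality for the fractional torsion function of any bounded open set, and deduce pointwise estimates for singular equations with bounded data. Previous symmetrization results for these problems compared only mass concentrations. The same method gives a pointwise comparison for Riesz equilibrium potentials. It also shows that the radius of the ball having the same $(-\Delta)^s$-capacity as a given compact set is nondecreasing in $s\in(0,1]$. In particular, the disc maximizes Newtonian capacity among plane sets of given logarithmic capacity, as conjectured by P\'olya and Szeg\H{o} in 1945.
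\end{abstract}

\section{Introduction}

Our starting point is the nonlocal Dirichlet problem
\begin{equation}\label{P}
\left\{
\begin{array}{ll}
(-\Delta)^su=\dfrac{f(x)}{u^{\gamma}}\qquad&\mbox{in }\Omega\\
u>0&\mbox{in }\Omega\\
u=0&\mbox{in }\R^N\setminus\Omega,
\end{array}
\right.
\end{equation}
where $0<s<1$, $\gamma\ge0$, $f\ge 0$, and $\Omega$ is a bounded open subset of $\R^N$, $N\ge2$. We want to bound the Schwarz rearrangement $u^\star$, at every point, by the solution of a radial problem in the centered ball $\Omega^\star=B_R$ with $|B_R|=|\Omega|$.

For $s=1$ and $\gamma=0$, Talenti's theorem \cite{T} states that
\begin{equation}\label{talenti}
u^\star(x)\le v(x),\qquad x\in\Omega^\star,
\end{equation}
where $v$ solves the problem in $\Omega^\star$ with datum $f^\star$. For $s<1$ the known substitute is the weaker comparison of mass concentrations
\begin{equation}\label{mass}
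\int_{B_r}u^\star\di x\le\int_{B_r}v\di x,\qquad r>0.
\end{equation}
Estimates of this type were obtained through the extension problem in \cite{DV,SVV}, and by a direct method in \cite{FV}. Brandolini, de Bonis, Ferone and Volzone \cite{BBFV} treated $\gamma>0$. In the sense of \eqref{mass}, they compared $u$ with the solution of the singular radial problem with datum $\|f\|_\infty$, and $u^{\gamma+1}$ with the solution of the linear radial problem with datum $(\gamma+1)f^\star$. Comparison of concentrations is also the tool behind the isoperimetric inequalities of \cite{BBFPV}.

Part of the loss from \eqref{talenti} to \eqref{mass} is unavoidable. One-dimensional counterexamples to \eqref{talenti} appear in \cite{FV}. El Karrouchi and Weth \cite[Theorem 1.1]{EW} then showed that, in a ball, \eqref{talenti} fails for \emph{every} bounded radial datum $f\ge0$ with $f\neq f^\star$. Since a nonconstant datum can be rearranged so as to increase along the radii, the only bounded profile left undecided is the constant one. This is the case of the torsion function, that is, of the mean exit time of the $2s$-stable process. Our first theorem settles it.

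For $x\in\Omega$ let
\begin{equation}\label{rho}
\rho_\Omega(x)=\delta\,\exp\left(\frac1{N\omega_N}\int_{\Omega\setminus B_\delta(x)}\frac{\di z}{|x-z|^N}\right),
\end{equation}
where $\omega_N=|B_1|$ and $B_\delta(x)\subset\Omega$; the choice of $\delta$ is irrelevant. Let also
\[
\kappa_s=\frac{\Gamma(N/2)}{4^s\,\Gamma(1+s)\,\Gamma(N/2+s)},
\]
so that $\kappa_s(R^2-|x|^2)_+^s$ is the torsion function of $B_R$ (see \cite{G}).

\begin{theorem}\label{th1}
Let $s\in(0,1)$, $N\ge2$, $\gamma\ge0$ and $0\le f\in L^\infty(\Omega)$, $f\not\equiv0$. Let $u$ be the weak solution to \eqref{P}, and let $v$ solve
\[
(-\Delta)^sv=(\gamma+1)\|f\|_\infty\quad\mbox{in }\Omega^\star,\qquad v=0\quad\mbox{in }\R^N\setminus\Omega^\star .
\]
Then
\begin{equation}\label{barrier}
u^{\gamma+1}\le(\gamma+1)\|f\|_\infty\,\kappa_s\,\rho_\Omega^{2s}\qquad\mbox{a.e. in }\Omega,
\end{equation}
and
\begin{equation}\label{main}
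u^\star(x)^{\gamma+1}\le v(x)\qquad\mbox{for every }x\in\Omega^\star.
\end{equation}
If equality holds in \eqref{main} at a single point, then $\Omega$ is a ball up to a null set.
\end{theorem}

For $\gamma=0$ and $f\equiv1$, \eqref{main} is exactly \eqref{talenti}, and both estimates are equalities for balls. Together with \cite{EW}, this gives a complete classification. Given a bounded, radially nonincreasing $f_0\ge0$ on $B_R$, the fractional version of \eqref{talenti} holds for all $\Omega$ and $f$ with $\Omega^\star=B_R$ and $f^\star=f_0$ \emph{if and only if} $f_0$ is constant. For $\gamma>0$ and constant $f$, \eqref{main} is the pointwise form of \cite[Theorem 1.2]{BBFV}. We do not know whether the comparison with the singular radial problem also holds pointwise.

The function $-2\log\rho_\Omega$ is the potential $h_\Omega$ from the theory of the logarithmic Laplacian \cite{CW}. The closest predecessor of \eqref{barrier} is due to Jarohs, Salda\~na and Weth \cite{JSW}, who bounded the maximum of the torsion function in terms of $\inf h_\Omega$.

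Our second theorem concerns the exterior problem. For a compact set $K\subset\R^N$ and $0<s<1$, let $U_{s,K}$ be the equilibrium potential of $K$ for the Riesz kernel $|x|^{2s-N}$. Let $R_s(K)$ be the radius of the ball that has the same capacity as $K$ for this kernel. We define $R_1(K)$ in the same way through the Newtonian capacity (the logarithmic capacity if $N=2$), and $R_0(K)$ through the volume. Let $K^\star$ be the closed centered ball of radius $R_0(K)$.

\begin{theorem}\label{th2}
Let $N\ge2$ and let $K\subset\R^N$ be compact.
\begin{itemize}
\item[(i)] If $|K|>0$ and $0<s<1$, then $(U_{s,K})^\star(x)\ge U_{s,K^\star}(x)$ for every $x\in\R^N$.
\item[(ii)] We have
\begin{equation}\label{radii}
R_s(K)\le R_t(K),\qquad 0\le s<t\le1.
\end{equation}
When $R_t(K)>0$, equality holds if and only if $K$ is the union of a closed ball and a set of zero capacity of order $t$.
\end{itemize}
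\end{theorem}

The case $s=0$ of \eqref{radii} is the known isocapacitary inequality, which for $t<1$ is due to Watanabe \cite{W}; see also \cite{B}. Now take $N=2$, $s=1/2$ and $t=1$. A disc of radius $r$ has Newtonian capacity $2r/\pi$ in $\R^3$, so \eqref{radii} reads
\[
\mathrm{Cap}_{\rm Newton}(K\times\{0\})\le\frac2\pi\,\mathrm{Cap}_{\log}(K)\qquad\mbox{for every compact }K\subset\R^2 .
\]
This inequality was conjectured by P\'olya and Szeg\H{o} \cite{PS}. Clark and Laugesen \cite{CL} record it as open, and we know of no later proof. They conjecture more generally that balls maximize ratios of Riesz capacities, and \eqref{radii} proves this for all pairs of kernel exponents in $[N-2,N)$.

Our proofs use neither rearrangement inequalities nor the isoperimetric inequality. They start from a classical fact: extended to $\R^{N+1}$, the equilibrium potentials of a ball of $\R^N$ have the same level sets for all $s\in(0,1)$, namely confocal spheroids. We attach to an arbitrary set a function $q$ that imitates the spheroidal coordinate, and we prove that
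\[
y\,|\nabla q|^2\le q\,\partial_yq,
\]
where $y>0$ is the extra variable. This inequality turns a solution for one order into a supersolution for every larger order. It also yields a monotone flux that measures level sets. For the order zero we obtain it from the bathtub principle. For positive orders we apply the maximum principle to a quotient of derivatives, in the spirit of the $P$-functions of Payne and Philippin \cite{PP}.

Section 2 collects the preliminaries and proves two lemmata on which everything rests. Theorems \ref{th1} and \ref{th2} are proved in Sections 3 and 4. Section 5 contains applications to torsion functions and Green functions.

\section{Notation and preliminaries}

\subsection{Functional setting}

Let $(-\Delta)^s$ be the operator on $\R^N$ with symbol $|\xi|^{2s}$. Its bilinear form is
\[
\cE(w,\varphi)=\frac{C_{N,s}}2\iint_{\R^{2N}}\frac{(w(x)-w(z))(\varphi(x)-\varphi(z))}{|x-z|^{N+2s}}\di x\di z,\qquad C_{N,s}=\frac{s4^s\Gamma(N/2+s)}{\pi^{N/2}\Gamma(1-s)} .
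\]
We write $X_0^s(\Omega)$ for the completion of $C_c^\infty(\Omega)$ with respect to $\cE$. If $\gamma=0$, the weak solution to \eqref{P} is the function $u\in X_0^s(\Omega)$ such that $\cE(u,\varphi)=\int f\varphi$ for all $\varphi\in X_0^s(\Omega)$. No regularity of $\Omega$ is needed in this case.

If $\gamma>0$ we assume, as in \cite{BBFV}, that $\partial\Omega$ is Lipschitz, and $u$ is the weak solution constructed in \cite{BDMP,CMSS}. We only use that $u$ is the a.e.\ limit of nonnegative weak solutions $u_k\in X_0^s(\Omega)\cap L^\infty(\Omega)$ of
\begin{equation}\label{pk}
(-\Delta)^su_k=\frac{\min\{f,k\}}{(u_k+1/k)^\gamma}\qquad\mbox{in }\Omega.
\end{equation}

Points of $\R^{N+1}$ are written $X=(x,y)$, and $\R^N$ is identified with $\{y=0\}$. Without a subscript, $\nabla$, $\dv$ and $\Delta$ act on all $N+1$ variables. For $\sigma\le1$ we set
\[
\cL_\sigma=\Delta+\frac{1-2\sigma}y\,\partial_y .
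\]
If $\phi$ is smooth and even in $y$, then $\phi_y/y$ extends smoothly across $y=0$, and
\begin{equation}\label{axis}
\cL_\sigma\phi=\Delta_x\phi+(2-2\sigma)\phi_{yy}\qquad\mbox{on }\{y=0\}.
\end{equation}
Hence $\cL_\sigma\phi\le0$ at every local maximum of $\phi$, including those with $y=0$. Since $\cL_\sigma x_1^2=2$, the weak maximum principle holds for such functions, with the usual proof.

The extension of Caffarelli and Silvestre \cite{CS} is
\[
\cP_sw(x,y)=p_{N,s}\int_{\R^N}\frac{y^{2s}\,w(z)}{|X-z|^{N+2s}}\di z,\qquad p_{N,s}=\frac{\Gamma(N/2+s)}{\pi^{N/2}\Gamma(s)} .
\]
The kernel has integral one, and $\cL_s\cP_sw=0$ for $y>0$. If $w$ is bounded, and $C^2$ near $x$, dominated convergence gives
\begin{equation}\label{DtN}
\lim_{y\to0^+}\frac{w(x)-\cP_sw(x,y)}{y^{2s}}=d_s(-\Delta)^sw(x),\qquad d_s=\frac{p_{N,s}}{C_{N,s}}=\frac{\Gamma(1-s)}{4^s\Gamma(1+s)} .
\end{equation}
We shall use two classical examples (see \cite{CS,CSS}):
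\begin{equation}\label{examples}
\cP_s\big(|\cdot|^{2s-N}\big)=|X|^{2s-N},\qquad \cP_s\big((x_1)_+^s\big)=2^{-s}\Big(\sqrt{x_1^2+y^2}+x_1\Big)^s .
\end{equation}

\subsection{Schwarz symmetrization and capacities}

For a measurable $w\ge0$ we put
\[
w^\star(x)=\inf\big\{\tau\ge0:\ |\{w>\tau\}|\le\omega_N|x|^N\big\}.
\]
This operation preserves order and commutes with positive powers. An inequality between distribution functions gives the same inequality between rearrangements.

We recall some facts from \cite[Chapters II and V]{L}. Let $0<s<1$ and let $K$ be compact. The equilibrium measure $\mu$ of order $s$ is supported in $K$, and its mass is the capacity of $K$. Its potential
\begin{equation}\label{U}
U_{s,K}(X)=\int_K|X-z|^{2s-N}\di\mu(z)
\end{equation}
is at most $1$, equals $1$ quasi-everywhere (hence a.e.) on $K$, and is smaller than $1$ off $K$. We use \eqref{U} for all $X\in\R^{N+1}$. Then $\cL_sU_{s,K}=0$ off $K$ and, by \eqref{examples}, $U_{s,K}$ coincides for $y>0$ with the extension of its trace.

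We call $K$ \emph{regular} if it is the closure of a smooth bounded open set. In that case $U_{s,K}$ is continuous and equals $1$ on $K$. Every compact $K$ is the intersection of a decreasing sequence of regular sets $K_j$. Along such a sequence $R_s(K_j)\to R_s(K)$ for all $s\in[0,1]$, and the equilibrium measures converge weakly. The potentials decrease, and they converge with all their derivatives locally uniformly off $K$.

\subsection{A key function}

For a smooth positive function $q(X)$ we define
\[
\cD q=\frac{q_y}y-\frac{|\nabla q|^2}q,\qquad \cA q=\Delta q+\cD q-\frac{Nq|\nabla q|^2}{1+q^2}.
\]
If $\Phi'(\tau)$ is a constant multiple of $\tau^{2\sigma-1}(1+\tau^2)^{-N/2}$, the chain rule gives
\begin{equation}\label{chain}
\cL_\sigma\Phi(q)=\Phi'(q)\,\big(\cA q-2\sigma\,\cD q\big).
\end{equation}
Thus a change of the order $\sigma$ is governed by the sign of $\cD q$.

The function
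\[
\Lambda(q)=\int_q^\infty\frac{\di\tau}{\tau(1+\tau^2)^{N/2}}
\]
is a decreasing bijection of $(0,\infty)$. For some constant $c_N$ it satisfies
\begin{equation}\label{asym}
\Lambda(q)=-\log q+c_N+O(q^2)\quad(q\to0),\qquad\Lambda(q)\sim q^{-N}/N\quad(q\to\infty).
\end{equation}
Given a bounded measurable $E\subset\R^N$ with $|E|>0$, we set
\[
I_E(X)=\frac1{N\omega_N}\int_E\frac{\di z}{|X-z|^N},\qquad q_E=\Lambda^{-1}(I_E),
\]
with $q_E=0$ where $I_E=\infty$. Off $\overline E$ these functions are smooth and even in $y$, and $\cL_0I_E=0$. By \eqref{chain}, it follows that
\begin{equation}\label{Aq}
\cA q_E=0 .
\end{equation}
Equivalently, the vector field
\begin{equation}\label{J}
J=-y\nabla I_E=\frac{y\,\nabla q_E}{q_E(1+q_E^2)^{N/2}}
\end{equation}
is divergence free for $y>0$. Its vertical component $m(\cdot,y)$ is the convolution of $\chi_E$ with $\omega_N^{-1}y^2(|x|^2+y^2)^{-N/2-1}$, a kernel of integral one. Therefore
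\begin{equation}\label{m}
m(\cdot,y)\to\chi_E\quad\mbox{in }L^1(\R^N)\quad\mbox{as }y\to0^+.
\end{equation}
For a ball, $q_E$ is the oblate spheroidal coordinate.

\begin{lemma}\label{ball}
If $B=B_r(a)$ and $y>0$, then $q_B(X)$ is the positive root $q$ of
\begin{equation}\label{spheroid}
\frac{|x-a|^2}{1+q^2}+\frac{y^2}{q^2}=r^2 .
\end{equation}
Moreover $\nabla q_B$ is a positive multiple of $\big(\frac{x-a}{1+q^2},\frac y{q^2}\big)$, and $\cD q_B=0$.
\end{lemma}

\begin{proof}
Take $a=0$. Let $q$ be the root of \eqref{spheroid}, and put $D=|x|^2(1+q^2)^{-2}+y^2q^{-4}$. Implicit differentiation gives
\[
qD\,\nabla q=\Big(\frac x{1+q^2},\frac y{q^2}\Big),\qquad qD\,\partial_rq=-r .
\]
Hence $|\nabla q|^2/q=1/(q^3D)=q_y/y$.

It remains to show that $I_B=\Lambda(q)$. Write $x=|x|e$ with $|e|=1$, and let $\alpha=|x|/\sqrt{1+q^2}$ and $\beta=r\sqrt{1+q^2}$. By \eqref{spheroid}, we have $\beta^2-\alpha^2=q^2(1+q^2)D>0$, and $|x-r\zeta|^2+y^2=|\alpha e-\beta\zeta|^2$ whenever $|\zeta|=1$. Since the Poisson kernel of a ball has integral one,
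\[
\partial_rI_B=\frac{r^{N-1}}{N\omega_N}\int_{|\zeta|=1}\frac{\di\mathcal H^{N-1}(\zeta)}{|\alpha e-\beta\zeta|^N}=\frac{r^{N-1}\beta^{2-N}}{\beta^2-\alpha^2}=\frac r{q^2D(1+q^2)^{N/2}}=\partial_r\Lambda(q).
\]
Both $I_B$ and $\Lambda(q)$ tend to $0$ as $r\to0$, so they coincide.
\end{proof}

\subsection{Two fundamental lemmata}

\begin{lemma}\label{key}
Let $E$ be bounded and measurable, with $|E|>0$. Then $\cD q_E\ge0$ in $\{y>0\}$. If equality holds at one point, then $E$ is a ball up to a null set.
\end{lemma}

\begin{proof}
By translation and scaling it is enough to consider $X=(0,1)$. Let
\[
\di\nu=\omega_N^{-1}(1+|z|^2)^{-N/2-1}\di z,
\]
and let $\bar z_E$ be the barycenter of $E$ with respect to $\nu$. Then
\begin{equation}\label{moments}
N I_E(X)=\int_E(1+|z|^2)\di\nu,\qquad\nabla I_E(X)=\nu(E)\,(\bar z_E,-1).
\end{equation}
Put $q=q_E(X)$ and $\theta=q^2/(1+q^2)$. Consider the ball $B=B_r(a)$ with
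\[
a=\bar z_E/\theta,\qquad r^2=(1-\theta)|a|^2+q^{-2}.
\]
By Lemma \ref{ball} and \eqref{moments} we have $q_B(X)=q$ and $\bar z_B=\theta a=\bar z_E$. In particular, $1+|z|^2$ has the same $\nu$-integral over $E$ and over $B$.

The function $(\chi_E-\chi_B)(|z-a|^2-r^2)$ is nonnegative. Expanding the square, we find
\begin{align*}
0\le\int(\chi_E-\chi_B)(|z-a|^2-r^2)\di\nu&=\big(\nu(E)-\nu(B)\big)\big(|a|^2-2\theta|a|^2-r^2-1\big)\\
&=\big(\nu(B)-\nu(E)\big)\big(\theta|a|^2+1+q^{-2}\big).
\end{align*}
So $\eta:=\nu(E)/\nu(B)\le1$, with equality only if $\chi_E=\chi_B$ a.e. By \eqref{moments}, $\nabla q_E=\eta\nabla q_B$ at $X$. Since $\cD q_B=0$, we conclude that
\[
\cD q_E(X)=\eta(1-\eta)\,\partial_yq_B(X),
\]
and $\partial_yq_B(X)>0$.
\end{proof}

The second lemma is an identity of Bochner type. We shall use it to prove the same inequality for equilibrium potentials.

\begin{lemma}\label{bochner}
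Let $0<s<1$ and $p=N-2s$. Let $\mu\ne0$ be a finite positive measure with compact support in $\R^N$, and let $V=1-\int|X-z|^{-p}\di\mu(z)$. Off the support of $\mu$ define
\[
H=\frac{V_y}y=p\int\frac{\di\mu(z)}{|X-z|^{p+2}}>0,\qquad\xi=\frac{\nabla V}H=(b_1,\dots,b_N,y),\qquad P=H|\xi|^2 .
\]
Where $\xi\ne0$, put $\lambda=\xi\cdot\nabla P/P$ and $n_i=e_i-2b_i\xi/|\xi|^2$ for $1\le i\le N$. Then
\begin{equation}\label{boch}
\frac{\cL_{s-1}P}{2H}=\frac{(\lambda+p)^2}N-p+S,\qquad S=\sum_{i=1}^N\Big|\nabla b_i-e_i+\frac{\lambda+p}N\,n_i\Big|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $b=(b_1,\dots,b_N)$. The equation $\cL_sV=0$ reads
\begin{equation}\label{transport}
\xi\cdot\nabla H=-H(\dv_xb+2-2s).
\end{equation}
It also gives $\cL_{s-1}V=2H$, whence $\cL_{s-1}(Hb_i)=2\partial_iH$. The integral formula for $H$ shows that $\cL_{s-1}H=0$. By the product rule,
\[
\cL_{s-1}(Hb_i^2)=2H|\nabla b_i|^2+4b_i\partial_iH,\qquad\cL_{s-1}(Hy^2)=(8-4s)H+4yH_y .
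\]
Adding these identities and using \eqref{transport}, we get
\begin{equation}\label{boch1}
\frac{\cL_{s-1}P}{2H}=\sum_i|\nabla b_i|^2-2\dv_xb+2s=\sum_i|\nabla b_i-e_i|^2-p .
\end{equation}
On the other hand, again by \eqref{transport},
\[
\lambda=\frac{\xi\cdot\nabla H}H+\frac{\xi\cdot\nabla|\xi|^2}{|\xi|^2}=-\dv_xb+2s+\frac2{|\xi|^2}\sum_ib_i\,\xi\cdot(\nabla b_i-e_i).
\]
This says that $\lambda+p=-\sum_i(\nabla b_i-e_i)\cdot n_i$. Since the $n_i$ are unit vectors, it follows that $S=\sum_i|\nabla b_i-e_i|^2-(\lambda+p)^2/N$, and \eqref{boch1} becomes \eqref{boch}.
\end{proof}

\section{Proof of Theorem \ref{th1}}

Throughout this section $y>0$, $q=q_\Omega$, and
\[
\rho(X)=\frac y{q(X)} .
\]
We proceed in five steps.

\medskip
\noindent\emph{Step 1. The trace of $\rho$}
\smallskip

Let $B_\delta(x)\subset\Omega$. By Lemma \ref{ball}, $I_{B_\delta(x)}(x,y)=\Lambda(y/\delta)$. Hence $q(x,y)\le y/\delta$. By \eqref{asym} and \eqref{rho} we also get
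\[
\Lambda(q(x,y))=I_\Omega(x,y)=-\log y+c_N+\log\rho_\Omega(x)+O(y^2).
\]
A second use of \eqref{asym} gives
\begin{equation}\label{trace}
\rho(x,y)=\rho_\Omega(x)+O(y^2)\qquad\mbox{as }y\to0,\mbox{ locally uniformly in }\Omega.
\end{equation}
In particular, \eqref{spheroid} yields $\rho_{B_R}(x)=\sqrt{R^2-|x|^2}$.

The function $\rho_\Omega$ is smooth in $\Omega$, because in any ball $B\subset\Omega$ we have
\[
\log\rho_\Omega(x)=\log\rho_B(x)+\frac1{N\omega_N}\int_{\Omega\setminus B}|x-z|^{-N}\di z .
\]
Finally, since $|\Omega|=|B_R|$,
\begin{equation}\label{top}
N\omega_N\log\frac R{\rho_\Omega(x)}=\int_{\R^N}\big|\chi_{B_R(x)}(z)-\chi_\Omega(z)\big|\,\big||x-z|^{-N}-R^{-N}\big|\di z .
\end{equation}
Thus $\rho_\Omega\le R$.

\medskip
\noindent\emph{Step 2. An explicit supersolution}
\smallskip

Let $w=\rho_\Omega^{2s}$ in $\Omega$ and $w=0$ elsewhere. We claim that
\begin{equation}\label{super}
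(-\Delta)^sw\ge1/\kappa_s\qquad\mbox{pointwise in }\Omega.
\end{equation}
Define
\[
W=y^{2s}\Theta(q),\qquad\Theta(q)=2s\int_q^\infty\frac{\di\tau}{\tau^{1+2s}(1+\tau^2)^{N/2}} .
\]
For every smooth $\phi$ one has $\cL_s(y^{2s}\phi)=y^{2s}\cL_{-s}\phi$. Therefore \eqref{chain}, \eqref{Aq} and Lemma \ref{key} give
\[
\cL_sW=2s\,y^{2s}\,\Theta'(q)\,\cD q\le0 .
\]
An integration by parts shows that
\[
\Theta(q)=\frac{q^{-2s}}{(1+q^2)^{N/2}}-N\int_q^\infty\frac{\tau^{1-2s}\di\tau}{(1+\tau^2)^{N/2+1}},
\]
and
\[
N\int_0^\infty\frac{\tau^{1-2s}\di\tau}{(1+\tau^2)^{N/2+1}}=\frac{\Gamma(1-s)\Gamma(N/2+s)}{\Gamma(N/2)}=\frac{d_s}{\kappa_s}.
\]
By \eqref{trace} we obtain
\begin{equation}\label{Wexp}
W(x,y)=w(x)-\frac{d_s}{\kappa_s}\,y^{2s}+O(y^2)\qquad\mbox{locally uniformly in }\Omega.
\end{equation}

Let $\psi\in C_c(\Omega)$ with $0\le\psi\le w$. By \eqref{Wexp} and the positivity of $W$, the supersolution $W-\cP_s\psi$ has nonnegative lower limit at every point of $\{y=0\}$ and at infinity. Hence $W\ge\cP_s\psi$. Letting $\psi$ increase to $w$ we get $W\ge\cP_sw$. Now \eqref{super} follows by comparing \eqref{Wexp} with \eqref{DtN}.

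\medskip
\noindent\emph{Step 3. Comparison with the approximating problems}
\smallskip

Put $M=(\gamma+1)\|f\|_\infty$. Let $u_k$ solve \eqref{pk}; if $\gamma=0$, take $u_k=u$ instead. The function $g_k(\tau)=(\tau+1/k)^{\gamma+1}-k^{-\gamma-1}$ is smooth and convex on $[0,\infty)$ and vanishes at $0$. So $z_k=g_k(u_k)$ belongs to $X_0^s(\Omega)$. By convexity,
\[
(g_k(a)-g_k(b))(\alpha-\beta)\le(a-b)\big(g_k'(a)\alpha-g_k'(b)\beta\big)\qquad\mbox{for }a,b,\alpha,\beta\ge0.
\]
Thus every Lipschitz $\varphi\ge0$ with compact support in $\Omega$ satisfies
\begin{equation}\label{sub}
\cE(z_k,\varphi)\le\cE\big(u_k,g_k'(u_k)\varphi\big)\le M\int_\Omega\varphi\di x\le\cE(M\kappa_sw,\varphi).
\end{equation}
The last inequality comes from \eqref{super}. Indeed, $w$ is bounded and is smooth near the support of $\varphi$, so $\cE(w,\varphi)$ converges absolutely and equals $\int\varphi\,(-\Delta)^sw$.

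Choose $\zeta_j\in C_c^\infty(\Omega)$ with $\zeta_j\to z_k$ in $X_0^s(\Omega)$. The function $\varphi_j=(\zeta_j-M\kappa_sw)_+$ is admissible in \eqref{sub}, so
\[
\cE(\varphi_j,\varphi_j)\le\cE(\zeta_j-M\kappa_sw,\varphi_j)\le\cE(\zeta_j-z_k,\varphi_j).
\]
By the Cauchy--Schwarz inequality, $\varphi_j\to0$ in $X_0^s(\Omega)$. This means that $z_k\le M\kappa_sw$ a.e. Letting $k\to\infty$ we obtain \eqref{barrier}.

\medskip
\noindent\emph{Step 4. The rearrangement of $\rho_\Omega$}
\smallskip

Since $v=M\kappa_s(R^2-|x|^2)_+^s$, estimate \eqref{main} follows from \eqref{barrier} once we prove that
\begin{equation}\label{rhostar}
\rho_\Omega^\star(x)\le\sqrt{R^2-|x|^2},\qquad|x|<R .
\end{equation}
By \eqref{J} and Lemma \ref{key},
\begin{equation}\label{Jrho}
J\cdot\nabla\rho=\frac{\rho^2\,\cD q}{(1+q^2)^{N/2}}\ge0 .
\end{equation}
Take $\phi\in C^1([0,\infty))$ with $\phi(0)=0$ and $0\le\phi'\in C_c(0,\infty)$, and consider the weighted flux
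\[
Q(y)=\int_{\R^N}\phi(\rho(x,y))\,m(x,y)\di x .
\]
We have $\dv J=0$, and $|J|\le Cy|x|^{-N-1}$ for large $|x|$. The divergence theorem therefore gives
\begin{equation}\label{flux}
Q(y_2)-Q(y_1)=\int_{\{y_1<y<y_2\}}\phi'(\rho)\,J\cdot\nabla\rho\di X .
\end{equation}
By \eqref{m} and \eqref{trace}, $Q(y)\to\int_\Omega\phi(\rho_\Omega)\di x$ as $y\to0$.

For $y\to\infty$ we substitute $x=y\zeta$. The definition of $I_\Omega$ and \eqref{asym} show that
\begin{equation}\label{infty}
\rho(y\zeta,y)\to\frac R{\sqrt{1+|\zeta|^2}}\quad\mbox{pointwise},\qquad y^Nm(y\zeta,y)\to\frac{R^N}{(1+|\zeta|^2)^{N/2+1}}\quad\mbox{in }L^1(\R^N).
\end{equation}
Hence $Q$ has a limit at infinity, which depends on $\Omega$ only through $R$. For the ball $B_R$ the flux is constant, because $\cD q_{B_R}=0$. The limit is therefore $\int_{B_R}\phi(\rho_{B_R})\di x$.

Set
\[
d(\tau)=\omega_N(R^2-\tau^2)_+^{N/2}-|\{\rho_\Omega>\tau\}| .
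\]
By the layer cake formula, \eqref{flux} becomes in the limit
\begin{equation}\label{deficit}
\int_0^\infty\phi'(\tau)\,d(\tau)\di\tau=\int_{\{y>0\}}\phi'(\rho)\,J\cdot\nabla\rho\di X\ge0 .
\end{equation}
Since $\phi'$ is arbitrary and $d$ is right continuous, $d\ge0$ everywhere. This proves \eqref{rhostar}.

\medskip
\noindent\emph{Step 5. The equality case}
\smallskip

Suppose that $\Omega$ is not a ball up to a null set. We show that \eqref{rhostar} is strict at every point.

The right-hand side of \eqref{top} is then positive for all $x\in\overline\Omega$, and it is lower semicontinuous in $x$ by Fatou's lemma. Hence $\rho_\Omega^\star(0)=\sup\rho_\Omega<R$.

Let now $0<|x|<R$ and $\tau_0=\sqrt{R^2-|x|^2}$. By \eqref{infty} and continuity, $\rho(X_0)=\tau_0$ at some point $X_0$ of the upper half-space. By \eqref{Jrho} and Lemma \ref{key}, $J\cdot\nabla\rho>0$ at $X_0$. In particular $\rho$ can be used as a coordinate near $X_0$. Hence there is $c>0$ such that the right-hand side of \eqref{deficit} is at least $c\int\phi'$ whenever $\phi'$ is supported close enough to $\tau_0$. So $d\ge c$ near $\tau_0$. For $\tau$ slightly smaller than $\tau_0$ this gives $|\{\rho_\Omega>\tau\}|<\omega_N|x|^N$, whence $\rho_\Omega^\star(x)\le\tau<\tau_0$. \hfill$\square$

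\begin{remark}
Estimate \eqref{barrier} has a classical relative in the plane. Let $\Omega$ be the image of the unit disc under a smooth conformal map $g(\zeta)=\zeta\exp\sum_{n\ge1}c_n\zeta^n$, and let $u$ be its torsion function for the Laplacian. Then $4u(0)$ is the squared Hardy norm $\|g\|_{H^2}^2$, while $\rho_\Omega(0)^2=\exp\sum n|c_n|^2$. Thus the inequality $u\le\kappa_1\rho_\Omega^2$ is here the first Lebedev--Milin inequality \cite[Chapter 5]{D}.
\end{remark}

\section{A comparison between different orders: proof of Theorem \ref{th2}}

For $0<s<1$ let
\[
\Phi_s(q)=\frac{2\,\Gamma(N/2)}{\Gamma(s)\Gamma(N/2-s)}\int_0^q\frac{\tau^{2s-1}\di\tau}{(1+\tau^2)^{N/2}},
\]
which increases from $0$ to $1$. If $R_s(K)>0$, we define $q_s$ on $\R^{N+1}\setminus K$ by
\[
1-U_{s,K}=\Phi_s(q_s).
\]
If $|K|>0$ we also put $q_0=q_K$. By \eqref{chain} and \eqref{Aq},
\begin{equation}\label{Aqs}
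\cA q_s=2s\,\cD q_s,\qquad0\le s<1 .
\end{equation}

When $K$ is a ball, $\cA q_0=\cD q_0=0$. Then $\cL_s\Phi_s(q_0)=0$, and the maximum principle gives $q_s=q_0$ for every $s$. For general $K$, formulas \eqref{U} and \eqref{asym} show that $|X|/q_s(X)$ has a limit at infinity, equal to $R_s(K)$ times a constant depending only on $N$ and $s$. The ball and \eqref{spheroid} identify the constant:
\begin{equation}\label{far}
\lim_{|X|\to\infty}\frac{|X|}{q_s(X)}=R_s(K).
\end{equation}

The core of the proof is the gradient estimate
\begin{equation}\label{grad}
\cD q_s\ge0\qquad\mbox{in }\R^{N+1}\setminus K .
\end{equation}
For $s=0$ this is Lemma \ref{key}. For $0<s<1$ we use the notation of Lemma \ref{bochner} with $V=1-U_{s,K}$, and we write $q=q_s$ and $\theta=q^2/(1+q^2)$. Define $F:(0,1)\to(0,\infty)$ by $F(\Phi_s(\tau))=\tau\Phi_s'(\tau)$. Differentiating, we find
\begin{equation}\label{F}
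F'(V)=2s-N\theta,\qquad F(V)F''(V)=-2N\theta(1-\theta).
\end{equation}
Moreover $F(V)\sim2sV$ as $V\to0$, and $F(V)\sim p(1-V)$ as $V\to1$. The function
\[
\eta=\frac P{F(V)}=\frac{|\nabla q|^2/q}{q_y/y}
\]
is smooth off $K$ and even in $y$. Estimate \eqref{grad} says that $\eta\le1$.

In Steps 1--4 we assume that $K$ is regular.

\medskip
\noindent\emph{Step 1. Behavior of $\eta$ at infinity and near $K$}
\smallskip

We claim that $\eta(X)\to1$ as $|X|\to\infty$ and as $X$ approaches $K$. At infinity,
\[
1-V\sim\mu(K)|X|^{-p},\qquad|\nabla V|\sim p\,\mu(K)|X|^{-p-1},\qquad H\sim p\,\mu(K)|X|^{-p-2}.
\]
Hence $P\sim p(1-V)\sim F(V)$.

Near $K$ we have $V\to0$. By continuity and evenness we may restrict ourselves to $y>0$. It is then enough to prove that
\begin{equation}\label{eta0}
\eta_0[V]:=\frac{|\nabla V|^2}{2sVH}=\frac{(2sh+yh_y)^2+y^2|\nabla_xh|^2}{2sh\,(2sh+yh_y)}\longrightarrow1,
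\end{equation}
where
\begin{equation}\label{h}
h=y^{-2s}V=p_{N,s}\int_{\R^N\setminus K}\frac{w(z)}{|X-z|^{N+2s}}\di z,\qquad w=V(\cdot,0).
\end{equation}
Near a point of the interior of $K$ in $\R^N$, the function $h$ is smooth and positive. So \eqref{eta0} is clear at such points.

At points of $\partial K$ we use a blow-up. Let $\delta=\mathrm{dist}(\cdot,K)$. By \cite[Theorem 1.2]{RS}, in a smooth bounded open set, a solution of the homogeneous Dirichlet problem with bounded datum, divided by the $s$-th power of the distance to the boundary, is continuous up to the boundary. We apply this to $\chi w$ in $B_r\setminus K$, where $r$ is large and $\chi\in C_c^\infty(B_r)$ equals $1$ near $K$. The datum $-(-\Delta)^s((1-\chi)w)$ is bounded, so $w/\delta^s$ extends continuously to $\partial K$. The extension is positive by the fractional Hopf lemma, since $w$ is positive and $s$-harmonic off $K$.

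Let $X_j=(x_j,y_j)$ converge to a point of $\partial K$. Let $z_j\in\partial K$ be the point nearest to $x_j$, and put $r_j=|X_j-z_j|$. Choose a rotation $O_j$ taking $e_1$ to the outer normal at $z_j$, and set
\[
w_j(x)=r_j^{-s}w(z_j+r_jO_jx),\qquad V_j=\cP_sw_j .
\]
Then $0\le w_j\le C|x|^s$, and $w_j$ converges locally uniformly to a positive multiple of $(x_1)_+^s$. By \eqref{examples} and dominated convergence,
\[
V_j\to V_\infty=c\,(\ell+x_1)^s,\qquad\ell=\sqrt{x_1^2+y^2},\quad c>0.
\]
Since $|\nabla(\ell+x_1)|^2=2(\ell+x_1)/\ell$ and $\ell_y=y/\ell$, we have $\eta_0[V_\infty]\equiv1$. The quantity $\eta_0$ is invariant under the rescaling, which takes $X_j$ to a point $(e_1\cos\alpha,\sin\alpha)$ with $0<\alpha<\pi$. It remains to show that $\eta_0[V_j]\to1$ uniformly on this half-circle. We split it into two arcs.

The arc $\pi/4\le\alpha\le\pi$ stays at distance at least $1/2$ from the support of $w_j$ when $j$ is large. By \eqref{h}, the functions $y^{-2s}V_j$ and their gradients converge uniformly on it. The limit is $h_\infty=c(\ell-x_1)^{-s}$, and
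\[
2sh_\infty+y\,\partial_yh_\infty=s\,h_\infty\,(\ell-x_1)/\ell>0
\]
on the arc. So we can pass to the limit in the second expression in \eqref{eta0}.

For the arc $0\le\alpha\le\pi/4$, note that $w_j$ is $s$-harmonic in $B_{3/4}(e_1)$ for large $j$. By the Poisson formula for a ball, $w_j$ converges in $C^2(\overline B_{1/2}(e_1))$. Splitting $w_j$ with a cutoff function, we see that $V_j$, $\nabla_xV_j$ and $\Delta_xV_j$ converge uniformly on $B_{1/3}(e_1)\times[0,1]$, which contains the arc. Integrating $\cL_sV_j=0$ in $y$ gives
\[
\frac{\partial_yV_j(x,y)}y=-\int_0^1\tau^{1-2s}\Delta_xV_j(x,\tau y)\di\tau,
\]
so this quotient converges uniformly as well. Both $V_\infty$ and $\partial_yV_\infty/y$ are positive on the arc. So we can pass to the limit in the first expression in \eqref{eta0}. The claim is proved.

\medskip
\noindent\emph{Step 2. The gradient estimate}
\smallskip

Suppose that $M=\sup\eta>1$, and write $M=1+\varepsilon$. By Step 1 the supremum is attained at some $X_0\notin K$, and $\xi(X_0)\ne0$. The function $P-MF(V)$ is nonpositive and vanishes at $X_0$. At this point, therefore,
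\[
P=MF(V),\qquad\lambda=MF'(V),\qquad\cL_{s-1}\big(P-MF(V)\big)\le0 .
\]
By \eqref{axis}, the last inequality also holds when $X_0$ lies on $\{y=0\}$.

We have $\cL_{s-1}F(V)=2HF'(V)+HPF''(V)$. Hence \eqref{boch} and \eqref{F} give, at $X_0$,
\begin{align}
\frac{\cL_{s-1}\big(P-MF(V)\big)}{2H}&=\frac{(\lambda+p)^2}N-(\lambda+p)+M^2N\theta(1-\theta)+S\notag\\
&=\varepsilon\left[(1-\theta)\Big(2s+\frac{4s^2\varepsilon}N\Big)+\theta\Big(p+\frac{p^2\varepsilon}N\Big)\right]+S .\label{positive}
\end{align}
For the second line we have substituted $\lambda+p=2s\varepsilon+N(1-M\theta)$. The last expression is positive, which is a contradiction. This proves \eqref{grad}.

\medskip
\noindent\emph{Step 3. Comparison result}
\smallskip

Let $0\le s<t<1$. By \eqref{chain}, \eqref{Aqs} and \eqref{grad},
\begin{equation}\label{supert}
\cL_t\Phi_t(q_s)=-2(t-s)\,\Phi_t'(q_s)\,\cD q_s\le0\qquad\mbox{in }\R^{N+1}\setminus K .
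\end{equation}
The function $\Phi_t(q_s)$ is nonnegative and tends to $1$ at infinity. The function $\Phi_t(q_t)$ is annihilated by $\cL_t$, tends to $0$ at $K$, and tends to $1$ at infinity. The maximum principle gives
\begin{equation}\label{qmono}
q_t\le q_s\qquad\mbox{in }\R^{N+1}\setminus K .
\end{equation}
By \eqref{far}, $R_s(K)\le R_t(K)$.

For $t=1$, the computation \eqref{supert} remains valid with $\Phi_t$ replaced by any primitive of $\tau(1+\tau^2)^{-N/2}$. By \eqref{axis}, $\cL_1$ reduces to $\Delta_x$ on $\{y=0\}$. We now work in $\R^N\setminus K$.

If $N\ge3$, the function $(1+q_s^2)^{1-N/2}$ is subharmonic, is at most $1$, and vanishes at infinity. It therefore lies below the Newtonian equilibrium potential, which behaves like $(R_1(K)/|x|)^{N-2}$ at infinity. By \eqref{far}, $R_s(K)\le R_1(K)$.

If $N=2$, the function $\frac12\log(1+q_s^2)$ is nonnegative and superharmonic. Let $g$ be the Green function of the unbounded component of $\R^2\setminus K$ with pole at infinity, so that $g(x)=\log(|x|/R_1(K))+o(1)$. The difference $\frac12\log(1+q_s^2)-g$ is bounded and superharmonic in that component, and its lower limit at $K$ is nonnegative. Hence it is nonnegative. Its limit at infinity is $\log(R_1(K)/R_s(K))$, so again $R_s(K)\le R_1(K)$.

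\medskip
\noindent\emph{Step 4. Level sets of the potential}
\smallskip

Let $J$ and $m$ be associated with $E=K$, and fix $\tau>0$. Take a nonincreasing $\phi\in C^1([0,\infty))$ with $\phi(0)=1$ and $\phi=0$ on $[\tau,\infty)$. Then $\phi(q_0)$ has bounded support. By \eqref{J} and Lemma \ref{key},
\[
J\cdot\nabla q_0\le(1+q_0^2)^{-N/2}\,\partial_yq_0\qquad\mbox{for }y>0 .
\]
We apply the divergence theorem and then integrate along vertical lines, on which $q_0$ is increasing. For every $y_0>0$ this gives
\begin{align*}
\int_{\R^N}\phi(q_0(x,y_0))\,m(x,y_0)\di x&=\int_{\{y>y_0\}}|\phi'(q_0)|\,J\cdot\nabla q_0\di X\\
&\le\big|\{x:q_0(x,0)<\tau\}\big|\int_0^\tau\frac{|\phi'(r)|\di r}{(1+r^2)^{N/2}} .
\end{align*}
By \eqref{m}, the left-hand side tends to $|K|$ as $y_0\to0$. Letting $\phi'$ concentrate at $\tau$, we obtain
\[
\big|\{x:q_0(x,0)<\tau\}\big|\ge(1+\tau^2)^{N/2}|K| .
\]
By \eqref{spheroid}, equality holds for a ball. Since $q_s\le q_0$ off $K$ and $U_{s,K}=1$ on $K$, we conclude that
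\begin{equation}\label{levels}
\big|\{x\in\R^N:U_{s,K}>1-\Phi_s(\tau)\}\big|\ge(1+\tau^2)^{N/2}|K|=\big|\{x\in\R^N:U_{s,K^\star}>1-\Phi_s(\tau)\}\big| .
\end{equation}

\medskip
\noindent\emph{Step 5. Passing to arbitrary compact sets}
\smallskip

Let regular sets $K_j$ decrease to $K$. Inequality \eqref{radii} passes to the limit. So do \eqref{grad} and \eqref{qmono}, provided $R_s(K)>0$.

The potentials $U_{s,K_j}$ decrease to $U_{s,K}$ a.e.\ in $\R^N$. Hence \eqref{levels} holds for $K$ with the set $\{U_{s,K}\ge1-\Phi_s(\tau)\}$ on its left-hand side. Applying this to $\tau'<\tau$ and letting $\tau'\to\tau$, we get \eqref{levels} itself. This proves (i).

\medskip
\noindent\emph{Step 6. The equality case}
\smallskip

Suppose first that $R_s(K)=R_t(K)>0$ with $0<s<t<1$. The function $\phi=\Phi_t(q_s)-\Phi_t(q_t)$ is nonnegative and satisfies $\cL_t\phi\le0$. By \eqref{far}, it is $o(|X|^{2t-N})$ at infinity. For large $r$, the mean
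\[
\bar\phi(r)=\int_{|X|=1}|y|^{1-2t}\phi(rX)\di\mathcal H^N(X)
\]
satisfies $(r^{N+1-2t}\bar\phi')'\le0$, by the divergence theorem. Thus $\bar\phi$ is a nonnegative concave function of $r^{2t-N}$ which is $o(r^{2t-N})$, and so it vanishes. Hence $\phi=0$ near infinity. By \eqref{supert} and analyticity, $\cD q_s=0$ in the whole of $\{y>0\}$.

In the notation of Step 2 we now have $P\equiv F(V)$. Computation \eqref{positive} applies at every point with $M=1$, and gives $S=0$ and $\lambda+p=N(1-\theta)$. Moreover $\nabla q/q=\nabla V/F(V)=\xi/|\xi|^2$. Therefore
\[
\nabla b_i=\theta e_i+2(1-\theta)\,b_i\frac\xi{|\xi|^2},\qquad\nabla\theta=2\theta(1-\theta)\frac\xi{|\xi|^2} .
\]
It follows that $\nabla(b_i/\theta)=e_i$. Hence $\xi=(\theta(x-a),y)$ for some $a\in\R^N$, and
\[
\nabla\left(\frac{|x-a|^2}{1+q^2}+\frac{y^2}{q^2}\right)=\frac2{q^2}\left(\xi-|\xi|^2\frac{\nabla q}q\right)=0 .
\]
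By Lemma \ref{ball} and \eqref{far}, $q_s=q_B$ for a closed ball $B$ of radius $R_s(K)$. So $U_{s,K}=U_{s,B}$ for $y>0$, and also for $y=0$ by monotone convergence. Since $U_{s,K}<1$ off $K$, we get $B\subset K$.

If $s=0$ or $t=1$, we apply this argument to two intermediate orders. In all cases, $K$ contains a closed ball $B$ with $R_t(B)=R_t(K)$. By uniqueness, $B$ and $K$ have the same equilibrium measure of order $t$. Its potential is maximal quasi-everywhere on $K$ and is strictly smaller outside $B$. Hence $K\setminus B$ has zero capacity of order $t$.

Conversely, if $K$ has this form, then $R_t(K)=R_t(B)=R_s(B)\le R_s(K)$, and equality holds in \eqref{radii}. \hfill$\square$

\section{Some consequences}

An inversion carries \eqref{qmono} back to the Dirichlet problem. Let $w_s$ and $G_s$ denote the torsion function and the Green function of $(-\Delta)^s$ in $\Omega$, and let
\[
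A_{N,s}=\frac{\Gamma(N/2-s)}{4^s\pi^{N/2}\Gamma(s)} .
\]
The monotonicity of $s\mapsto w_s(x)$ was studied in \cite{JSW}, and it requires a condition on $\Omega$. Part (a) below shows that no condition is needed after the normalization suggested by the ball. Part (b) turns the formula of M.~Riesz for the Green function of a ball into an upper bound for every bounded open set. It therefore gives a pointwise estimate for \eqref{P} with $\gamma=0$ and arbitrary $f\ge0$.

\begin{theorem}\label{th3}
Let $\Omega\subset\R^N$, $N\ge2$, be a bounded open set and let $x\in\Omega$.
\begin{itemize}
\item[(a)] The function $s\mapsto\big(w_s(x)/\kappa_s\big)^{1/s}$ is nonincreasing on $(0,1)$.
\item[(b)] For $0<s<1$ and $z\in\Omega\setminus\{x\}$,
\[
G_s(x,z)\le A_{N,s}\,\frac{\Phi_s(q)}{|x-z|^{N-2s}},\qquad\mbox{where}\quad\Lambda(q)=\frac1{N\omega_N}\int_{\R^N\setminus\Omega}\frac{|x-z|^N\di\zeta}{|x-\zeta|^N|z-\zeta|^N}.
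\]
If $\Omega$ is a ball, equality holds for all $x$ and $z$.
\end{itemize}
\end{theorem}

\begin{proof}
By exhaustion we may assume that $\Omega$ is smooth, and by translation that $x=0$. Write $z^*=z/|z|^2$. The set $K=\{0\}\cup\{z^*:z\notin\Omega\}$ is a regular compact set with $0$ in its interior. The Kelvin transform gives (see \cite[Chapter IV]{L})
\[
G_s(0,z)=A_{N,s}|z|^{2s-N}\big(1-U_{s,K}(z^*)\big)=A_{N,s}|z|^{2s-N}\,\Phi_s\big(q_s(z^*,0)\big).
\]
The change of variable $\zeta\mapsto\zeta^*$ shows that the number $q$ in (b) is $q_0(z^*,0)$. So (b) follows from $q_s\le q_0$. If $\Omega$ is a ball, then so is $K$, and $q_s=q_0$.

Integrating in $z$ and using \eqref{h}, we obtain
\[
w_s(0)=A_{N,s}\int_{\R^N\setminus K}\frac{1-U_{s,K}(\zeta)}{|\zeta|^{N+2s}}\di\zeta=\frac{A_{N,s}}{p_{N,s}}\lim_{y\to0^+}\frac{\Phi_s(q_s(0,y))}{y^{2s}}=\kappa_s\left(\lim_{y\to0^+}\frac{q_s(0,y)}y\right)^{2s}.
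\]
Hence (a) follows from \eqref{qmono}.
\end{proof}

\begin{remark}
Let $v$ be the torsion function of $\Omega^\star$. By Theorem \ref{th1},
\[
\int_\Omega\phi(w_s)\di x\le\int_{\Omega^\star}\phi(v)\di x
\]
for every nondecreasing $\phi$, whereas \eqref{mass} gives this only when $\phi$ is also convex. If $\Omega$ is smooth and $\delta=\mathrm{dist}(\cdot,\partial\Omega)$, we may also divide the inequality $|\{0<w_s\le\tau\}|\ge|\{0<v\le\tau\}|$ by $\tau^{1/s}$ and let $\tau\to0$. The result is an isoperimetric inequality for the fractional normal derivative,
\[
\int_{\partial\Omega}\Big(\frac{w_s}{\kappa_s\delta^s}\Big)^{-1/s}\di\mathcal H^{N-1}\ge\frac{N\omega_N}2\,R^{N-2},
\]
with equality for balls.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BDMP} {\sc B. Barrios, I. de Bonis, M. Medina, and I. Peral}, \emph{Semilinear problems for the fractional laplacian with a singular nonlinearity}, Open Math. 13 (2015), 390--407.

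\bibitem{B} {\sc D. Betsakos}, \emph{Symmetrization, symmetric stable processes, and Riesz capacities}, Trans. Amer. Math. Soc. 356 (2004), 735--755.

\bibitem{BBFPV} {\sc B. Brandolini, I. de Bonis, V. Ferone, G. Piscitelli, and B. Volzone}, \emph{First eigenvalue and torsional rigidity: isoperimetric inequalities for the fractional Laplacian}, arXiv:2512.17400 (2025).

\bibitem{BBFV} {\sc B. Brandolini, I. de Bonis, V. Ferone, and B. Volzone}, \emph{Comparison results for a nonlocal singular elliptic problem}, arXiv preprint (2022).

\bibitem{CSS} {\sc L. Caffarelli, S. Salsa, and L. Silvestre}, \emph{Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, Invent. Math. 171 (2008), 425--461.

\bibitem{CS} {\sc L. Caffarelli and L. Silvestre}, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007), 1245--1260.

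\bibitem{CMSS} {\sc A. Canino, L. Montoro, B. Sciunzi, and M. Squassina}, \emph{Nonlocal problems with singular nonlinearity}, Bull. Sci. Math. 141 (2017), 223--250.

\bibitem{CW} {\sc H. Chen and T. Weth}, \emph{The Dirichlet problem for the logarithmic Laplacian}, Comm. Partial Differential Equations 44 (2019), 1100--1139.

\bibitem{CL} {\sc C. Clark and R. S. Laugesen}, \emph{Maximizing Riesz capacity ratios: conjectures and theorems}, arXiv preprint (2024).

\bibitem{DV} {\sc G. di Blasio and B. Volzone}, \emph{Comparison and regularity results for the fractional Laplacian via symmetrization methods}, J. Differential Equations 253 (2012), 2593--2615.

\bibitem{D} {\sc P. L. Duren}, Univalent Functions, Springer, New York, 1983.

\bibitem{EW} {\sc Y. El Karrouchi and T. Weth}, \emph{On a fractional boundary version of Talenti's inequality in the unit ball}, arXiv:2411.14534 (2024).

\bibitem{FV} {\sc V. Ferone and B. Volzone}, \emph{Symmetrization for fractional elliptic problems: a direct approach}, Arch. Ration. Mech. Anal. 239 (2021), 1733--1770.

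\bibitem{G} {\sc R. K. Getoor}, \emph{First passage times for symmetric stable processes in space}, Trans. Amer. Math. Soc. 101 (1961), 75--90.

\bibitem{JSW} {\sc S. Jarohs, A. Salda\~na, and T. Weth}, \emph{A new look at the fractional Poisson problem via the logarithmic Laplacian}, J. Funct. Anal. 279 (2020), 108732.

\bibitem{L} {\sc N. S. Landkof}, Foundations of Modern Potential Theory, Springer, Berlin, 1972.

\bibitem{PP} {\sc L. E. Payne and G. A. Philippin}, \emph{On some maximum principles involving harmonic functions and their derivatives}, SIAM J. Math. Anal. 10 (1979), 96--104.

\bibitem{PS} {\sc G. P\'olya and G. Szeg\H{o}}, \emph{Inequalities for the capacity of a condenser}, Amer. J. Math. 67 (1945), 1--32.

\bibitem{RS} {\sc X. Ros-Oton and J. Serra}, \emph{The Dirichlet problem for the fractional Laplacian: regularity up to the boundary}, J. Math. Pures Appl. 101 (2014), 275--302.

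\bibitem{SVV} {\sc Y. Sire, J. L. V\'azquez, and B. Volzone}, \emph{Symmetrization for fractional elliptic and parabolic equations and an isoperimetric application}, Chin. Ann. Math. Ser. B 38 (2017), 661--686.

\bibitem{T} {\sc G. Talenti}, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 3 (1976), 697--718.

\bibitem{W} {\sc T. Watanabe}, \emph{The isoperimetric inequality for isotropic unimodal L\'evy processes}, Z. Wahrsch. Verw. Gebiete 63 (1983), 487--499.

\end{thebibliography}
\end{document}
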